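\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\TT{\mathbb{T}}
\newcommand\CI{\mathcal{C}^\infty}
\newcommand\cG{\mathcal{G}}
\newcommand\cE{\mathcal{E}}
\newcommand\cS{\mathcal{S}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\Op{\operatorname{Op}}
\newcommand\dist{\operatorname{dist}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\renewcommand\Box{\square}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title[Self-adjointness and stable null completeness]{Essential
self-adjointness of the wave operator and stable null completeness}
\author{Claude}
\date{Autonomous unpublished manuscript}

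\begin{abstract}
We show that the wave operator of a metric of conformally bounded geometry,
in particular of a scattering metric, is essentially self-adjoint if the
null geodesic flow is stably complete. In dimension at least three this is
the weakest $C^1$-open sufficient condition. The proof gives a more general
criterion which allows trapping. Geodesic completeness itself is neither
necessary nor sufficient, even on closed Lorentzian manifolds; this
disproves both directions of a conjecture of Colin de Verdi\`ere and
Le Bihan.
\end{abstract}
\maketitle

\section{Introduction}
This paper is about the condition on the geodesic flow which makes the wave
operator $\Box_g$ essentially self-adjoint. Vasy \cite{Vasy} proved essential
self-adjointness for scattering (sc-) metrics which are non-trapping, in the
sense that all null bicharacteristics run from a manifold of radial sources
at infinity to a manifold of radial sinks. We replace this by a completeness
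condition, which requires no structure at infinity, and we determine how far
that condition can be weakened.

Let $(X,h)$ be a connected Riemannian manifold of bounded geometry and
dimension $n\geq2$. Norms $|\cdot|$ refer to $h$, and a tensor is called
{\em uniform} if it is bounded together with all of its $h$-covariant
derivatives. Fix a smooth $\rho:X\to(0,1]$ with $d\log\rho$ uniform. Let $\cG$
be the set of metrics $g$ on $X$, of any indefinite signature, such that
$\hat g=\rho^2g$ and $\hat g^{-1}$ are uniform. The {\em $C^1$ topology} on
$\cG$ is given by $\|\hat g-\hat g'\|_{C^1(X,h)}$. If $X$ is the interior of a
compact manifold with boundary $M$, $\rho=x$ is a boundary defining function,
and $h=x^2g_0$ with $g_0$ a Riemannian sc-metric, then $\cG$ consists of the
sc-metrics whose coefficients are symbols of order $0$.

An {\em $\ep$-ray} of $g$ is a regular $C^2$ curve $\gamma:[0,S)\to X$ with
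$$
|\hat g(\dot\gamma,\dot\gamma)|+|\nabla^g_{\dot\gamma}\dot\gamma|
\leq\ep|\dot\gamma|^2 .
$$
We call $g$ {\em stably null complete} if, for some $\ep>0$, every $\ep$-ray
with $S<\infty$ has finite $h$-length. For $\ep=0$ this would be ordinary null
completeness. Essential self-adjointness always refers to the domain
$\CI_c(X)\subset L^2(X,dg)$.

\begin{thm}\label{thm:main}
If $g\in\cG$ is stably null complete, then $\Box_g$ is essentially
self-adjoint. Every non-trapping sc-metric is stably null complete. Moreover,
for $n\geq3$ and $g\in\cG$ the following are equivalent:
\begin{enumerate}
\item $g$ is stably null complete;
\item $\Box_{g'}$ is essentially self-adjoint for all $g'$ in a
$C^1$-neighborhood of $g$;
\item all $g'$ in a $C^1$-neighborhood of $g$ are geodesically complete;
\item all $g'$ in a $C^1$-neighborhood of $g$ are null geodesically complete.
\end{enumerate}
\end{thm}

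The first assertion comes from a criterion which also applies in the presence
of trapping. Let $G$ be the dual metric function,
$\Sigma=\{G=0\}\subset T^*X\setminus0$, and $\kappa=\rho^2|\zeta|$ for
$\zeta\in T^*X$; up to bounded factors $\kappa$ is the $h$-speed of the geodesic.
On $\Sigma$, uniformity is understood in the sense of symbols of order $0$,
see Section~\ref{sec:background}.

\begin{thm}\label{thm:Lyap}
Let $g\in\cG$. Suppose there is a smooth real function $\phi$ on
$\Sigma_1=\Sigma\cap\{\kappa\geq1\}$ with compact sublevel sets, with $d\phi$
uniform, and with $H_G\phi$ bounded from above. Then $P=\Box_g+B$ is
essentially self-adjoint for every symmetric first order differential operator
$B$ with uniform coefficients.
\end{thm}

This applies to asymptotically stationary spacetimes with an arbitrary Cauchy
surface of bounded geometry (Corollary~\ref{cor:stat}), and to sc-metrics with
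trapped null geodesics (Corollary~\ref{cor:trap}).

One would most like to drop the word `stably' and to have an equivalence for
each individual metric. On closed manifolds this was conjectured by Colin de
Verdi\`ere and Le Bihan \cite[Conjecture~1.1]{CL}, for all symmetric second
order operators. Both implications are false.

\begin{thm}\label{thm:counter}
There are closed Lorentzian $4$-manifolds $(N,g)$ such that
\begin{enumerate}
\item $g$ is geodesically complete, but $\Box_g$ is not essentially
self-adjoint;
\item $g$ is null incomplete, but $\Box_g$ is essentially self-adjoint.
\end{enumerate}
Both also occur for Lorentzian sc-metrics on $5$-manifolds with non-empty
boundary.
\end{thm}

The question of essential self-adjointness was raised by Derezi\'nski and
Siemssen, who settled the static case \cite{DS1} and conjectured a general
result \cite{DS2}. Besides \cite{Vasy}, the closest results are those of
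Nakamura and Taira on long range perturbations of flat metrics \cite{NT1,NT2}
and on asymptotically static spacetimes with compact Cauchy surface
\cite{NT3}, and that of Jia, Molodyk and Sussman on radiative spacetimes
\cite{JMS}. All of these assume non-trapping and a model at infinity. In the
asymptotically Minkowski case Taira \cite{Taira} showed that non-trapping
implies completeness. Stability of completeness was studied by Beem and
Ehrlich \cite{BE}. Kami\'nski \cite{Kaminski} gave a non-compact complete
spacetime on which essential self-adjointness fails, and \cite{CL} shows that
it fails on generic Lorentzian $2$-tori.

The proofs in \cite{Vasy,NT2,NT3,JMS} show that a solution of $Pu=\pm iu$ is
regular enough to integrate by parts. We prove no regularity. Instead we use a
single commutator with a cutoff in phase space, in the spirit of the
commutator theorems of Nelson and Faris--Lavine \cite{FL}, and we obtain $\phi$
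from a variational problem. For the converse we perturb the metric so that it
guides a Gaussian beam to infinite frequency in finite time.

We mention what is not proved. The converse in Theorem~\ref{thm:main} is not
obtained for $n=2$, and the perturbations it uses are symbolic, but need not
be smooth up to $\pa M$. The sc-metrics of Theorem~\ref{thm:counter} have
trapping at $\pa M$; we do not know whether such examples can be flat outside
a compact set. The limiting absorption principle is not discussed.

\section{Background}\label{sec:background}
Write $G=\rho^2\hat G$. We identify $T^*X\setminus0$ with
$S^*X\times\RR_{\log|\zeta|}$ and give it the product metric; in
$|\zeta|\geq1$ the uniform functions are then the symbols of order $0$. The
hypersurface $\Sigma$ has bounded geometry and finitely many components. The
form $d\log\kappa$ is uniform, and so is the dilation invariant vector field
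$$
W=\kappa^{-1}H_G,
$$
which is tangent to $\Sigma$. Its flow parameter $\tau$ is related to the
affine parameter by $d\tau=\kappa\,ds$. Since $\hat g$ is uniformly
non-degenerate, there is a uniform homogeneous retraction $\pi$ of a conic
neighborhood $\{|\hat G|<C^{-1}|\zeta|^2\}$ onto $\Sigma$ which preserves the
base point and $|\zeta|$.

We use the standard calculus of pseudodifferential operators with uniform
symbol estimates on $(X,h)$, see \cite{Shubin} and \cite[\S18.1]{Hormander},
with a properly supported quantization such that $\Op(1)=I$. We need the
formulae for products and commutators, the $L^2$-boundedness in order $0$, and
the sharp G{\aa}rding inequality: if $e\in S^1$ is real and bounded from
below, then so is $\re\Op(e)$. All bounds are uniform on bounded sets of
symbols. We have $dg=e^{w}dh$ with $dw$ uniform, so conjugation by $e^{w/2}$
turns $P$ into a symmetric operator on $L^2(X,dh)$ with uniform coefficients
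and principal symbol $G$. We fix a proper function $f\geq1$ on $X$ with $df$
uniform (a smoothed distance function), and a non-increasing
$\chi\in\CI(\RR)$ with $\chi=1$ on $(-\infty,\frac12]$ and $\chi=0$ on
$[1,\infty)$.

A {\em $\delta$-orbit} is a locally Lipschitz path $q:[0,\infty)\to\Sigma$ with
$$
\int_j^{j+1}|q'-W(q)|\,d\tau\leq\delta,\qquad j=0,1,2,\ldots
$$
It is {\em fast} if $\inf\kappa\circ q>0$. By Gr\"onwall's inequality the
points $q_j=q(j)$ satisfy $\dist(q_{j+1},e^Wq_j)=O(\delta)$.

Any sequence with this last property can be {\em glued} as follows. On
$[j,j+1]$ the orbits $e^{(\tau-j)W}q_j$ and $e^{(\tau-j-1)W}q_{j+1}$ are
$O(\delta)$-close with all derivatives. Interpolate between their base curves
along short $h$-geodesics, and linearly between their values of $\log\kappa$,
using a fixed cutoff. This gives a curve $c(\tau)$ in $X$ and a function
$\kappa_c(\tau)>0$ with $\kappa_c(j)=\kappa(q_j)$. Here $|c'|$ is bounded
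below, and $c'$ and $\nu=\kappa_c'/\kappa_c$ are uniform, with bounds
independent of $\delta$. Moreover
\begin{equation}\label{eq:defect}
\hat g(c',c')=O(\delta),\qquad \nabla^g_{c'}c'+\nu c'=O(\delta)
\end{equation}
with all derivatives, because both expressions vanish for true orbits.

\begin{lemma}\label{lem:fast}
A metric $g\in\cG$ fails to be stably null complete if and only if it has a
fast $\delta$-orbit for every $\delta>0$. The stably null complete metrics
form a $C^1$-open set, and they are geodesically complete.
\end{lemma}

\begin{proof}
Along an $\ep$-ray, or any geodesic, $\log|\dot\gamma|$ is a Lipschitz function
of $h$-arclength. Hence if $S<\infty$ and the length is infinite, then
$|\dot\gamma|\to\infty$. For such an $\ep$-ray the covector
$\zeta=\frac12g\dot\gamma$ satisfies $|\hat G|\leq C\ep|\zeta|^2$, and it solves
Hamilton's equations up to an error $O(\ep\kappa)$. So $\pi(\zeta)$,
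parameterized by $d\tau=\kappa\,ds$, is a fast $C\ep$-orbit. Conversely, glue
a fast $\delta$-orbit and reparameterize $c$ by
$ds=e^{-\delta\tau}\kappa_c^{-1}d\tau$. By \eqref{eq:defect} the result is a
$C\delta$-ray of infinite length on a bounded interval.

If $g'$ is sufficiently $C^1$-close to $g$, then an $\ep/2$-ray of $g'$ is an
$\ep$-ray of $g$, which gives openness. Finally, an incomplete geodesic has
infinite length, since otherwise it would stay in a compact subset of $TX$.
Thus $|\dot\gamma|\to\infty$, while
$\hat g(\dot\gamma,\dot\gamma)=\rho^2g(\dot\gamma,\dot\gamma)$ stays bounded. For
every $\ep>0$, a tail of $\gamma$ is therefore an $\ep$-ray.
\end{proof}

\section{Lyapunov functions and essential self-adjointness}
\label{sec:esa}

\begin{proof}[Proof of Theorem~\ref{thm:Lyap}]
Choose $\psi\in S^0$, $0\leq\psi\leq1$, supported in the domain of $\pi$ and in
$\kappa\geq3/2$, and equal to $1$ on $\Sigma\cap\{\kappa\geq2\}$. Set
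$$
a_R=\psi\,\chi(\phi\circ\pi-R)+(1-\psi)\,\chi(f+\log\langle\zeta\rangle-R).
$$
These symbols are compactly supported and bounded in $S^0$, and on any compact
set they equal $1$ for large $R$. So $A_R=\Op(a_R)\to I$ strongly.

The symbols $b_R=H_Ga_R$ are bounded in $\rho^2S^1$; in particular
$|b_R|\leq C(1+\kappa)$. On $\Sigma\cap\{\kappa\geq2\}$ we have
$b_R=\chi'(\phi-R)H_G\phi\geq-C$. For $K\geq4$ put $\theta=1-\chi(\kappa/K)$ and
$$
c_R=\theta\,\frac{b_R-\psi\,b_R\circ\pi}{G},\qquad
e_R=b_R-c_RG=(1-\theta)b_R+\theta\psi\,b_R\circ\pi .
$$
On the support of $\theta$ the numerator of $c_R$ vanishes at $\Sigma$, so $c_R$
is bounded in $S^{-1}$, uniformly in $R$ and $K$. It is supported in
$|\zeta|\geq K/2$, so its $S^0$ seminorms are $O(1/K)$. Fix $K$ such that
$\|\Op(c_R)\|\leq1$ for all $R$. Then $e_R$ is bounded in $S^1$, $e_R\geq-C$,
and
\begin{equation}\label{eq:comm}
i[P,A_R]=\Op(e_R)+\Op(c_R)P+E_R,\qquad \sup_R\|E_R\|<\infty .
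\end{equation}
All terms of \eqref{eq:comm} have compactly supported smooth kernels, so they
can be applied to any distribution.

Suppose $u\in L^2$ and $Pu=-i\mu u$ with $\mu>0$. Then
$\langle i[P,A_R]u,u\rangle=-2\mu\langle A_Ru,u\rangle$, so \eqref{eq:comm} and
the sharp G{\aa}rding inequality give
$$
2\mu\re\langle A_Ru,u\rangle\leq(C+\mu)\|u\|^2,
$$
with $C$ independent of $R$ and $\mu$. Letting $R\to\infty$ shows that $u=0$ if
$\mu>C$. The complex conjugate of $P$ is an operator of the same form, so the
same is true for $Pu=i\mu u$. Both deficiency indices thus vanish.
\end{proof}

We now construct $\phi$. Cost functions of the following kind are familiar
from Aubry--Mather theory, cf.\ \cite{FP}, and the smoothing is that of Greene
and Wu \cite{GW}.

\begin{prop}\label{prop:phi}
If $g$ is stably null complete, then it satisfies the hypothesis of
Theorem~\ref{thm:Lyap}.
\end{prop}

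\begin{proof}
Choose $\delta$ such that there is no fast $2\delta$-orbit. We work in one
component of $\Sigma$, with a base point $o$. Define the cost of a Lipschitz
path $q:[0,T]\to\Sigma$ as
$$
\int_0^T\Big(\kappa(q)^{-1}+\big(|q'-W(q)|-\delta\big)_+\Big)\,d\tau,
$$
and let $D(p,q)$ be the infimum of the costs of paths from $p$ to $q$, with $T$
arbitrary. Then $D$ satisfies the triangle inequality. Running along a path
very quickly shows that $D(p,q)\leq\dist(p,q)$, so $D$ is Lipschitz in each
variable.

We claim that $D(o,q)\to\infty$ as $q\to\infty$. Otherwise
$\Phi(p)=\liminf_{q\to\infty}D(p,q)$ is finite. If $\dist(o,p)<r$, then paths
from $p$ to distant points cross the compact sphere of radius $r$ about $o$.
Taking a limit of the crossing points of almost optimal paths, we find $p'$ on
this sphere with $D(p,p')+\Phi(p')\leq\Phi(p)$. Iterating from $p_0=o$ gives
$p_r\to\infty$ with $\sum_rD(p_r,p_{r+1})\leq\Phi(o)$, hence an unbounded path of
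finite cost. Its length up to time $T$ is at most its cost plus $CT$, so it is
defined on $[0,\infty)$. A tail of it is a $2\delta$-orbit. On this tail
$\log\kappa$ has bounded oscillation on unit intervals and
$\int\kappa^{-1}d\tau<\infty$, so $\kappa\to\infty$. This contradicts the choice
of $\delta$.

Let $m$ be a smooth radial probability density supported in the unit ball of
$\RR^{\dim\Sigma}$. For small $r>0$ set
$$
\phi(q)=\int_{T_q\Sigma}D\big(o,\exp_q(rv)\big)\,m(v)\,dv .
$$
As $D(o,\cdot)$ is Lipschitz and proper and $\Sigma$ has bounded geometry,
$d\phi$ is uniform and $\phi$ has compact sublevel sets. Let $q(\tau)$ be an
orbit of $W$, and let $v(\tau)$ be parallel along it, $|v|\leq1$. Then
$\tilde q=\exp_q(rv)$ satisfies $|\tilde q'-W(\tilde q)|\leq Cr\leq\delta$, and so
$$
D(o,\tilde q(T))-D(o,\tilde q(0))\leq\int_0^T\kappa(\tilde q)^{-1}d\tau
\leq C\int_0^T\kappa(q)^{-1}d\tau .
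$$
Averaging in $v$ gives $W\phi\leq C/\kappa$, that is, $H_G\phi\leq C$.
\end{proof}

This proves the first assertion of Theorem~\ref{thm:main}. The second is a
special case of the next proposition.

\begin{prop}\label{prop:Morse}
Suppose that a uniformly continuous map from $\Sigma/\RR_+$ to a compact metric
space $\bar\Sigma$ takes the flow of $W$ to a continuous flow. Suppose that
$L_1,\ldots,L_N\subset\bar\Sigma$ are disjoint compact invariant sets, and that
every orbit outside their union tends backward to some $L_i$ and forward to
some $L_j$ with $j>i$. Suppose finally that over a neighborhood of each $L_j$
either $W\log\kappa\leq-C^{-1}$, or $W\log x_j\geq C^{-1}$ for a bounded function
$x_j>0$ on $X$ with $d\log x_j$ bounded. Then $g$ is stably null complete.
\end{prop}

\begin{proof}
By Conley's theorem on Morse decompositions \cite{Conley}, there is a
continuous $F$ on $\bar\Sigma$ which equals $j$ on $L_j$ and strictly increases
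along all other orbits. Then $\Delta=F\circ e^W-F\geq0$ vanishes only on
$\bigcup L_j$. For a $\delta$-orbit $q$, the numbers $F_k=F(q(k))$ satisfy
$F_{k+1}\geq F_k+\Delta(q(k))-o(1)$ as $\delta\to0$, uniformly in $q$ and $k$.

Fix a small $\theta>0$. If $\delta$ is small enough, then $F_k$ never decreases by
more than $\theta/2$ in one step, and it increases by a definite amount whenever
$\dist(F_k,\ZZ)\geq\theta/2$. So it eventually stays in one interval
$[j-\theta,j+\theta]$, and then $\Delta(q(k))\leq3\theta$. For small $\theta$ and
$\delta$, compactness shows that $q$ eventually stays in the given neighborhood
of $L_j$. The second alternative would then give $x_j\to\infty$ along $q$, which
is impossible. The first gives $\kappa\to0$. So no $\delta$-orbit is fast.
\end{proof}

For an sc-metric let $\bar\Sigma\subset{}^{\mathrm{sc}}S^*M$ be the
characteristic set at fiber infinity. Here $\kappa=x|\zeta|_{g_0}$. If $g$ is
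non-trapping in the sense of \cite{Vasy}, all orbits in $\bar\Sigma$ outside
the source $L_-$ and the sink $L_+$ run from $L_-$ to $L_+$. These sets are the
boundaries at fiber infinity of manifolds of critical points of the rescaled
flow. The manifolds lie over $\pa M$, are transversal to fiber infinity, and are
non-degenerate in the normal directions. Therefore
\begin{equation}\label{eq:radial}
\mp W\log x>0,\qquad W\log|\zeta|_{g_0}=0\qquad\text{on }L_\pm .
\end{equation}
Proposition~\ref{prop:Morse} applies with $L_1=L_-$, $x_1=x$ and $L_2=L_+$, which
proves the second assertion of Theorem~\ref{thm:main}. The same argument covers
the metrics of \cite{NT2}, whose flow over $\pa M$ is that of a flat metric.

\begin{rem}
The conditions \eqref{eq:radial} are much stronger than necessary. Multiply the
Minkowski metric by a positive function equal to $|z|^{2a}$ for $|z|\geq1$, where
$a>-1$. This is an sc-metric with $x=|z|^{-1-a}$. Along outgoing null geodesics
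$|\zeta|_{g_0}\sim|z|^{-a}$ and $\kappa\sim|z|^{-1-2a}$. So \eqref{eq:radial} holds
only for $a=0$, whereas Proposition~\ref{prop:Morse} applies for all $a>-1/2$.
For $a<-1/2$ the metric is null incomplete.

Proposition~\ref{prop:Morse} also allows saddle points. These occur for the
radiative spacetimes of \cite{JMS}, which lie in $\cG$ for an edge-b metric $h$.
Their flow, as described in \cite{Sussman} and \cite[\S4.6]{MV}, has one radial
set in each sheet at which $\kappa$ decays, and the other radial sets repel from
a boundary hypersurface. We do not reprove that description, and we make no
use of it.
\end{rem}

We turn to two situations in which Theorem~\ref{thm:Lyap} applies without
stable completeness. In the first nothing is assumed about spatial trapping,
spatial infinity, or the limiting stationary metrics.

\begin{cor}\label{cor:stat}
Let $X=\RR_t\times Y$ and $h=dt^2+h_Y$, where $(Y,h_Y)$ has bounded geometry, and
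let $\rho=1$. Let $g\in\cG$ be Lorentzian. Suppose that $dt$ and a uniform vector
field $T$ are uniformly timelike, and that
$$
\sum_{k\in\ZZ}\ \sup_{[k,k+1]\times Y}|\mathcal L_Tg|<\infty .
$$
Then the operators $P$ of Theorem~\ref{thm:Lyap} are essentially self-adjoint.
\end{cor}

\begin{proof}
Choose a uniform integrable function $\beta(t)\geq|\mathcal L_Tg|$. On $\Sigma$
both $|\zeta(T)|$ and $|H_Gt|$ are comparable to $|\zeta|$, and
$|H_G(\zeta(T))|\leq C\beta|\zeta|^2$. For $C'$ large, the function
$$
\ell=|\zeta(T)|\exp\Big(-C'\operatorname{sgn}(H_Gt)\int_0^t\beta\Big)
$$
satisfies $H_G\ell\leq0$, and it is comparable to $|\zeta|$. Since
$|H_Gf|\leq C|\zeta|$, we can take $\phi=\log(\ell+f)$.
\end{proof}

\begin{cor}\label{cor:trap}
Let $g$ be an sc-metric with a source $L_-$ and a sink $L_+$ over $\pa M$
satisfying \eqref{eq:radial}. Let $K\subset\bar\Sigma$ be a compact invariant set
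over $M^\circ$ such that all other orbits run from $L_-$ to $K$, from $K$ to
$L_+$, or from $L_-$ to $L_+$. Suppose that on a conic neighborhood of $K$ in
$\Sigma$ there is a smooth $\ell>0$, homogeneous of degree $1$, with
$H_G\ell\leq0$. Then the operators $P$ of Theorem~\ref{thm:Lyap} are essentially
self-adjoint.
\end{cor}

\begin{proof}
We may take $x=1$ near the projection of $K$. Extend $\ell$ to $\Sigma$ so that
$\ell=|\zeta|_{g_0}$ near $\pa M$. There is a smooth Lyapunov function
$m:\bar\Sigma\to[-\frac12,\frac12]$ with $m=\mp\frac12$ on $L_\pm$, $Wm\leq0$, and
$Wm<0$ off $L_-\cup K\cup L_+$. (For each of the two attractor--repeller pairs,
average a cutoff over long times as in \cite{FS}, and take a rapidly convergent
convex combination of these averages.) Put
$$
\lambda=\log\ell+m\,(C-\log x),\qquad
W\lambda=W\log\ell-m\,W\log x+(C-\log x)Wm .
$$
The sum of the first two terms of $W\lambda$ is bounded. It is non-positive near
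$K$ by assumption, and near $L_\pm$ by \eqref{eq:radial}. Hence $W\lambda\leq0$ for
large $C$. On $\Sigma_1$ the function $x\ell$ is bounded below, so
$$
\lambda\geq\tfrac12\log\ell-C'\geq\tfrac12|\log x|-C''.
$$
All derivatives of $\lambda$ are $O(1+|\log x|)$, so we can take
$\phi=\log(\lambda+C''+1)$.
\end{proof}

For example, on $\RR^2\times\RR^2$ with polar coordinates $(r_i,\theta_i)$ and dual
variables $(\xi_i,J_i)$, let $G=\xi_1^2-\xi_2^2+a_1J_1^2-a_2J_2^2$, where
$a_i(r_1,r_2)>0$ equals $r_i^{-2}$ outside a compact subset of $(0,\infty)^2$.
The geodesics with $J=0$ are straight lines, so the conserved quantity $\ell=|J|$
is positive on the trapped set. If $a_1=a_2=1$ on an open set, there are closed
null geodesics.

\section{Perturbations and the failure of self-adjointness}
By Lemma~\ref{lem:fast} and Section~\ref{sec:esa}, condition (i) of
Theorem~\ref{thm:main} implies (ii), (iii) and (iv). As (iii) implies (iv), the
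following proposition completes the proof of the theorem.

\begin{prop}\label{prop:converse}
If $n\geq3$ and $g\in\cG$ is not stably null complete, then $g$ is a $C^1$-limit of
null incomplete metrics in $\cG$ whose wave operators are not essentially
self-adjoint.
\end{prop}

\begin{proof}
Replacing $g$ by $-g$ if necessary, we assume that $g$ has at least two positive
directions. Let $\eta>0$ be small and $\delta=\eta^3$. Constants in $O(\eta)$ and
$O(\delta)$ are independent of $\eta$; other constants may depend on it. We
multiply $\kappa$ by a large constant, which slows down $W$. Then arcs of
parameter length $10$ of the curves below are short and almost straight, so they
have embedded tubular neighborhoods of a fixed radius.

\smallskip
{\em Step 1: an almost null curve.}
Take a fast $\delta$-orbit, and put $q_j=q(j)$. Suppose first that for some $i<j$
the images of $q_i$ and $q_j$ in $\Sigma/\RR_+$ are $\delta$-close. We then repeat
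the block $q_i,\ldots,q_{j-1}$, dilated by the powers of a suitable constant, and
glue. This gives periodic $c$ and $\nu$ satisfying \eqref{eq:defect}. After
reversing $\tau$ if necessary, $\kappa_c$ does not decrease over a period. In this
{\em periodic case} we regard $c$ as defined on $I=\RR/N\ZZ$, where
$N\geq10/\eta$ is an even multiple of the period. If there are no such $i,j$, we
glue the $q_j$ and let $I=[0,\infty)$; the images of the $q_j$ are then
$\delta$-separated. In both cases $\inf_{\tau\geq0}\kappa_c>0$, and each unit ball of
$X$ meets a bounded number of the arcs $c([j,j+1])\subset c(I)$.

Complete $c'$ to a uniform frame $c',e_0,\ldots,e_{n-2}$ over $I$ such that, in the
coordinates $(\tau,v,y)\mapsto\exp^h_{c(\tau)}w$, $w=ve_0+\sum y_ie_i$, we have on
the axis $w=0$
\begin{equation}\label{eq:axis}
\hat g=\hat g(c',c')\,d\tau^2+2\,d\tau\,dv+\sum s_i\,dy_i^2,\qquad
s_i\in\{1,-\tfrac12\},\quad s_1=1 .
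\end{equation}
To do so, take $e_0$ null in the Lorentzian plane spanned by $c'$ and
$h^{-1}\hat gc'$, and split the $\hat g$-orthogonal complement of this plane into
positive and negative parts by means of $h$. In the periodic case these bundles
are trivial because $N$ is an even multiple of the period. The bounds on the
frame can be taken independent of $\eta$.

\smallskip
{\em Step 2: a null curve.}
Let $\hat g_1=\hat g-\eta^2h$. We look for a $g_1$-null curve of the form
$v=\eta^2V(\tau)$, $y=\eta Y(\tau)$, by a corrugation as in convex integration.
On the axis,
$\pa_{y_i}\hat g_{\tau\tau}=-2\hat g(e_i,\nabla^{\hat g}_{c'}c')=O(\delta)$ by
\eqref{eq:defect}. So the null condition, divided by $\eta^2$, reads
\begin{equation}\label{eq:null}
2V'+\beta_0V+\sum s_i(Y_i')^2+\beta_1(Y,Y')+\beta_2(Y,Y)=|c'|^2+O(\eta).
\end{equation}
Here $\beta_0(\tau)$ and the bilinear forms $\beta_1(\tau),\beta_2(\tau)$ are uniform.
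The error is a smooth function of $(\tau,V,Y,V',Y')$, which is $O(\eta)$ with all
derivatives when the last four variables are bounded. Given $Y$, this is an ODE
for $V$. Fix $0\neq\sigma\in\CI_c((0,1))$, and on $[j,j+1]$ take
$$
Y_1=A_j\,\omega^{-1}\sigma(\tau-j)\sin\omega(\tau-j),\qquad Y_i=0\quad(i>1).
$$
If $\omega$ is a large constant, independent of $\eta$, then the solution with
$V(j)=0$ has
$$
V(j+1)=\alpha_j-\alpha_j'A_j^2+O(\eta),
$$
also after differentiation in $A_j$, with $\alpha_j,\alpha_j'$ in a fixed compact
subset of $(0,\infty)$. We choose $A_j>0$ so that $V(j+1)=0$. This yields a smooth
$g_1$-null curve over $I$ which is $O(\eta)$-close to $c$ with all derivatives.
Note that $|\pa V(j+1)/\pa A_j|$ is bounded below.

\smallskip
{\em Step 3: a uniformly embedded null curve.}
Fix $\sigma_1\in\CI_c((-1,2))$ equal to $1$ on $[0,1]$. Given $j$ and a small
$\theta=(\theta_0,\theta')\in\RR\times\RR^{n-2}$, add $\sigma_1(\tau-j)\theta'$ to $Y$.
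By the implicit function theorem we can readjust $A_{j-1}$ so that $V(j)$ changes
by $\theta_0$, and then $A_{j+1}$ so that $V(j+2)$ is unchanged. The null curve
changes only over $(j-1,j+2)$, by $O(|\theta|)$ with all derivatives. For
$\tau\in[j,j+1]$, the map taking $(\tau,\theta)$ to the point of the new curve is
bi-Lipschitz, uniformly in $j$.

The part of the curve with parameter outside $(j-1,j+2)$ has bounded length in
any unit ball, so there its $2d$-neighborhood has volume $O(d^{n-1})$. Hence the
set of $\theta$ for which the arc over $[j,j+1]$ comes within distance $d$ of that
part has measure $O(d^{n-2})$. Since $n\geq3$, for each $\ep_1>0$ there is $d>0$,
independent of $j$, such that some $|\theta|<\ep_1$ gives distance at least $d$.

Following Donaldson \cite{Donaldson}, color the indices with finitely many colors
so that the arcs $c([j-1,j+2])$ of one color are at mutual distance at least $1$.
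This is possible by Step~1. Treat all indices of one color simultaneously, and
the colors in succession. Take the successive $\ep_1$ so small that the
separations obtained earlier are at most halved in total. After discarding an
initial arc if $I=[0,\infty)$, we have a $g_1$-null curve $c_1$ which is
$O(\eta)$-close to $c$ with all derivatives, and which has an embedded tubular
neighborhood of positive radius.

\smallskip
{\em Step 4: an incomplete null geodesic.}
Put $\kappa_1=e^{\eta\tau}\kappa_c$. Then
$$
F=\nabla^{g_1}_{c_1'}c_1'+(\nu+\eta)c_1'=O(\eta),\qquad \hat g_1(F,c_1')=0 .
$$
From now on $(\tau,v,y)$ are the coordinates of \eqref{eq:axis} for $c_1$ and
$\hat g_1$. Let
$$
\hat g_2=\hat g_1+\chi(|w|/d)\,\big(2\hat g_1(F,w)+Q_1(\tau)y\cdot y\big)\,d\tau^2,
$$
where the uniform symmetric matrix $Q_1$ on $I$ will be chosen in Step~5,
independently of $d$. If $I=[0,\infty)$, we also cut the perturbation off near
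$\tau=0$ and discard another initial arc. For small $d$ we have $g_2\in\cG$ and
$\|\hat g_2-\hat g\|_{C^1}=O(\eta)$. The formula for the Christoffel symbols gives
$\nabla^{g_2}_{c_1'}c_1'=\nabla^{g_1}_{c_1'}c_1'-F$. So $c_1$ is a null geodesic of
$g_2$ with affine parameter $ds=d\tau/\kappa_1$, and it is incomplete.

\smallskip
{\em Step 5: a Gaussian beam.}
We adapt the Gaussian beam construction, cf.\ \cite{Ralston}, to a frequency
which grows along the beam. We work on the tube $\tau\geq0$, $|w|<d$, unrolled in
the periodic case, and write $\hat G$ for the dual metric of $\hat g_2$. We have
$$
\Box_{g_2}=\rho^{(n+2)/2}\hat P\rho^{-(n-2)/2},\qquad \hat P=\Box_{\hat g_2}+U,
$$
with $U$ real and uniform. Put $k(\tau)=\kappa_1(\tau)\rho(c_1(\tau))^{-2}$ and
$b=k'/k$. Then $b$ is uniform and $C^{-1}e^{\eta\tau}\leq k\leq Ce^{C\tau}$.

On the axis $\det\hat g_2$ is constant, $\hat G^{\tau v}=1$,
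$\hat G^{yy}=S=\operatorname{diag}(1/s_i)$, and the other components vanish. The
covectors $k\,dv$ along the axis form a null bicharacteristic, so Hamilton's
equations determine the linear terms of $\hat G^{vv}$:
$$
\hat G^{vv}=-2bv+Qy\cdot y+O(v^2+|v||y|+|y|^3),\qquad
\hat G^{yv}=By+O(|v|+|y|^2).
$$
Adding a matrix to $Q_1$ subtracts it from $Q$ and leaves $b$ and $B$ unchanged.
So we may prescribe $Q(\tau)$.

Now let $V=kv$ and $Y=k^{1/2}y$. By Taylor expansion, for every $J$,
\begin{equation}\label{eq:expand}
k^{-(n-2)/4}\hat P\,k^{(n-2)/4}=kL+k^{1/2}R_J+k^{-J}R_J'
\end{equation}
in the variables $(\tau,V,Y)$, where, with $B_1=B+\frac b2I$,
$$
L=2D_VD_\tau+SD_Y\cdot D_Y+D_V(B_1Y\cdot D_Y+D_Y\cdot B_1Y)+(QY\cdot Y)D_V^2 .
$$
(The term $2kbD_VVD_V$ coming from $2D_vD_\tau$ cancels the one coming from
$-2bD_vvD_v$.) The differential operator $R_J$ has coefficients which are
polynomial in $(V,Y)$ and uniform in $\tau$. Those of $R_J'$ are polynomially
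bounded with all derivatives, uniformly in $\tau$.

Let $\cS_*$ be the space of Schwartz functions of $(V,Y)$ whose Fourier transform
in $V$ is supported in $\xi\in[1,2]$. It is preserved by $D_V^{-1}$ and by
differential operators with polynomial coefficients. After the Fourier transform
and the substitution $\tilde Y=\xi^{1/2}Y$, the operator $L$ becomes
$2\xi(D_\tau+\mathcal H)$, where $\mathcal H$ has the Weyl symbol
$$
\tfrac12S\upsilon\cdot\upsilon+B_1\tilde Y\cdot\upsilon+\tfrac12Q\tilde Y\cdot\tilde Y .
$$
The eigenvalues of $S$ lie in $\{1,-2\}$, so no two of them add up to zero. Hence
there is a uniform symmetric $Z(\tau)$ with $SZ+ZS=-(B_1+B_1^T)$. We prescribe
$$
Q=S-Z'-ZSZ-ZB_1-B_1^TZ .
$$
Conjugating $D_\tau+\mathcal H$ by $e^{iZ\tilde Y\cdot\tilde Y/2}$ then replaces the
symbol of $\mathcal H$ by
$$
\tfrac12(S\upsilon\cdot\upsilon+S\tilde Y\cdot\tilde Y)+(B_1+SZ)\tilde Y\cdot\upsilon .
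$$
Since $B_1+SZ$ is antisymmetric, the quantization of this symbol commutes with the
harmonic oscillator. Consequently the propagator from time $\tau'$ to time $\tau$
of the equation $La=0$ is bounded on $\cS_*$, uniformly in $\tau$ and $\tau'$. It
also preserves $\langle D_Va,a\rangle_{L^2(dVdY)}$.

Let $a_0\neq0$ be an $\cS_*$-valued solution of $La_0=0$. Solve
$La_{j+1}=-k^{-1/2}R_Ja_j$ by Duhamel's formula, starting from $\tau=+\infty$. Then
$a_j=O(e^{-j\eta\tau/2})$ in $\cS_*$, together with all $\tau$-derivatives. If first
$J$ and then $J'$ are large, the operator \eqref{eq:expand} maps
$a=\sum_{j\leq J'}a_j$ to a function which is $O(e^{-\tau})$ and rapidly decaying in
$(V,Y)$. Set
$$
u=\rho^{(n-2)/2}\,(1-\chi(\tau))\,\chi(2|w|/d)\,k^{(n-2)/4}a .
$$
The cutoff in $w$ causes errors $O(k^{-\infty})$. We have $dv\,dy=k^{-n/2}dV\,dY$.
So on the part of the tube over $[\tau,\tau+1]$, the $L^2(dg_2)$ norms of $u$ and
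$\Box_{g_2}u$ are $O(\kappa_1^{-1/2})=O(e^{-\eta\tau/2})$ and $O(e^{-\tau})$.

\smallskip
{\em Step 6: the flux.}
Let $\sharp$ denote push-forward from the tube to $X$; in the periodic case this
is the sum over the sheets. By the exponential decay, $u^\sharp$ and
$(\Box_{g_2}u)^\sharp$ lie in $L^2$. With $\chi_T=\chi(\tau-T)$ we have
$u_T=(\chi_Tu)^\sharp\in\CI_c(X)$ and
$$
\Box_{g_2}u_T=(\chi_T\Box_{g_2}u)^\sharp+e_T,\qquad
e_T=([\Box_{g_2},\chi_T]u)^\sharp .
$$
As $T\to\infty$, $e_T\to0$ in distributions. If $I=[0,\infty)$, this is because its
support leaves every compact set. In the periodic case it follows by integration
by parts in $v$, since the $v$-frequencies of $a$ are at least $k$. Thus
$\Box_{g_2}u^\sharp=(\Box_{g_2}u)^\sharp\in L^2$. By \eqref{eq:expand}, on the tube
$$
\langle[\Box_{g_2},\chi_T]u,\chi_Tu\rangle
=C_0\int-2i\chi_T'\chi_T\langle D_Va,a\rangle\,d\tau+o(1)
\longrightarrow iC_0\langle D_Va_0,a_0\rangle,
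$$
where $C_0>0$ and $\langle D_Va_0,a_0\rangle>0$. In the periodic case
$\langle e_T,u_T\rangle$ also contains $O(T)$ cross terms with earlier sheets. But
$k(\tau+N)\geq e^{\eta N}k(\tau)>4k(\tau)$, so the $v$-frequencies of $a$ on those
sheets are at most $k/2$, and these terms are $O(k^{-\infty})$. Since
$\langle\Box_{g_2}u_T,u_T\rangle$ is real, we conclude that
$$
\im\langle\Box_{g_2}u^\sharp,u^\sharp\rangle=-C_0\langle D_Va_0,a_0\rangle\neq0 .
$$
So the adjoint of $\Box_{g_2}|_{\CI_c(X)}$ is not symmetric.
\end{proof}

\begin{rem}
If a null geodesic stays in a compact set, then the repetition in Step~1 gives
fast $\delta$-orbits for all $\delta$. Thus on a closed manifold of dimension at
least $3$, the indefinite metrics whose wave operator is not essentially
self-adjoint are $C^1$-dense among all indefinite metrics.
\end{rem}

\section{Classical and quantum completeness}
We finally prove Theorem~\ref{thm:counter}. We separate variables on a torus
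bundle, as was done for Riemannian Sol-manifolds in \cite{BDV}. That classical and
quantum completeness can differ for Schr\"odinger operators on the line goes back
to Rauch and Reed \cite{RR}. The point here is to obtain suitable potentials from
a smooth metric on a closed manifold, for all values of the conserved momenta at
once.

The symmetric matrix $A=(\min(i,j))_{i,j=1}^3\in SL_3(\ZZ)$ has the irreducible
characteristic polynomial $\lambda^3-6\lambda^2+5\lambda-1$. Its eigenvalues are
$e^{\mu_i}$ with
$$
\mu_1>0>\mu_2>\mu_3,\qquad \mu_1+\mu_2=-\mu_3>0 .
$$
Let $y_1,y_2,y_3$ be linear coordinates along an orthonormal eigenbasis, and let
$\TT^3=\RR^3/2\pi\ZZ^3$. For an integer $m\geq3$, let $N$ be the quotient of
$\RR_t\times\TT^3$ by $F(t,y)=(t+m,A^my)$. With $(\sigma,\xi)$ dual to $(t,y)$, the
functions $\sigma$ and $p_i=e^{\mu_it}\xi_i$ descend to $T^*N$.

Both metrics below have the form $G=\sigma^2+V_\xi(t)$, with volume density
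$dt\,dy$. Along the geodesic flow $\xi$ and $G$ are conserved, and $\dot t=2\sigma$.
So a geodesic is complete provided $t$ stays bounded on bounded parameter
intervals. For a lattice vector $\xi\neq0$, the map
$$
\mathcal U_\xi\varphi=\sum_{j\in\ZZ}\big(\varphi(t)e^{i\xi\cdot y}\big)\circ F^j
$$
is a multiple of an isometry $L^2(\RR)\to L^2(N)$. It maps $\CI_c(\RR)$ into
$\CI(N)$, and it intertwines $D_t^2+V_\xi$ with $\Box_g$, also in the sense of
distributions. The ranges of these maps, one for each $A^m$-orbit, together with the
functions of $t$ alone, give an orthogonal decomposition of $L^2(N)$.

\begin{proof}[Proof of Theorem~\ref{thm:counter}(ii)]
Take $G=\sigma^2+p_1^2-p_2^2+p_3^2$. There are null geodesics with
$\xi_1=\xi_3=0$ and $\dot t=-2e^{\mu_2t}|\xi_2|\neq0$. They reach $t=-\infty$ in finite
time.

On the other hand, a lattice vector $\xi\neq0$ has all $\xi_i\neq0$. Indeed, the
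rational vectors orthogonal to an eigenvector form a proper $A$-invariant rational
subspace, which is trivial by irreducibility. Hence $V_\xi\to+\infty$ as
$t\to\pm\infty$. So each $D_t^2+V_\xi$ is essentially self-adjoint on $\CI_c(\RR)$,
with discrete spectrum. It follows that $\Box_g$ is essentially self-adjoint, and
that its closure has an orthonormal basis of eigenfunctions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}(i)]
Choose a smooth $m$-periodic function $b$ as follows. Let $b=\sqrt{1-t^2}$ for
$|t|\leq\frac14$ and $b=-1$ on $[\frac m3,\frac{2m}3]$. Just outside this interval let
$b=-1+e^{-1/d}$, where $d$ is the distance to it. Elsewhere in $(0,m)$ let $|b|<1$.
Take the Lorentzian metric
$$
G=\sigma^2-p_1^2+(p_2+bp_1)^2+p_3^2,\qquad
V_\xi=-(1-b^2)p_1^2+2bp_1p_2+p_2^2+p_3^2 .
$$

{\em Completeness.} For $t\leq0$ we have $V_\xi\geq-\xi_1^2$, so $\dot t$ is bounded
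there along each geodesic. If $\xi_1\xi_2\neq0$, then
$V_\xi\geq2|\xi_1\xi_2|e^{-\mu_3t}$ at the points where
$b=\operatorname{sgn}(\xi_1\xi_2)$. These barriers are arbitrarily high, so $t$ is
bounded above. If $\xi_1\xi_2=0$, then $V_\xi\geq0$ on the intervals where $b=-1$, so
crossing each of them takes at least a fixed time. Thus all geodesics are complete.

{\em Failure of essential self-adjointness.} Fix a lattice vector with
$\xi_1\xi_2>0$, and let $q=-V_\xi$. We show that, for large $m$, all real solutions of
$\varphi''+q\varphi=0$ are square integrable near $+\infty$. By Weyl's alternative
\cite[Appendix to \S X.1]{RS}, there is then $0\neq\varphi\in L^2(\RR)$ with
$(D_t^2+V_\xi)\varphi=i\varphi$. So $\mathcal U_\xi\varphi$ is a non-zero $L^2$ solution of
$\Box_gu=iu$.

Where $q>0$, put
$$
\cE=q^{1/2}\varphi^2+q^{-1/2}\Big(\varphi'+\frac{q'}{4q}\varphi\Big)^2 .
$$
Differentiation gives the Liouville--Green estimate
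\begin{equation}\label{eq:LG}
|(\log\cE)'|\leq|q^{-1/4}(q^{-1/4})''|\leq|q''|q^{-3/2}+|q'|^2q^{-5/2}.
\end{equation}
Write $t=jm+s$ with $-\frac14\leq s\leq m-\frac14$. Let $\lambda=|\xi_1|e^{\mu_1mj}$ and
$\theta=(\mu_1+\mu_2)/\mu_1\in(0,1)$. Then, with a constant $\gamma>0$,
$$
q=\lambda^2w(s)-2\gamma\lambda^\theta b(s)e^{(\mu_1+\mu_2)s}+O(1),\qquad
w=(1-b^2)e^{2\mu_1s},
$$
and this may be differentiated twice. We take $j$ large, depending on $m$, and
consider three regions.

For $|s|\leq\lambda^{-1/2}$, rescale by $s=\lambda^{-1/2}r$. The equation becomes
$\varphi_{rr}+\tilde q\varphi=0$, where $\tilde q=q/\lambda\to r^2$ in $C^2([-1,1])$ as
$j\to\infty$, because $\theta<1$. So $\cE(\lambda^{-1/2})\leq C\cE(-\lambda^{-1/2})$, and
$\varphi^2\leq C\lambda^{-1/2}\cE(-\lambda^{-1/2})$ in this region, with an absolute
constant $C$.

For $\lambda^{-1/2}\leq|s|\leq\frac14$ we have $q\geq C^{-1}\lambda^2s^2$,
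$|q'|\leq C\lambda^2|s|$ and $|q''|\leq C\lambda^2$, again with $C$ independent of $m$.
The right side of \eqref{eq:LG} is at most $C\lambda^{-1}|s|^{-3}$, whose integral is
bounded by an absolute constant.

For $\frac14\leq s\leq m-\frac14$, the function $w$ vanishes only where $b=-1$, and there
the second term of $q$ is positive. Hence $q\geq C_m^{-1}(\lambda^2w+\lambda^\theta)$. By
the choice of $b$, we have $|w'|+|w''|\leq C_{m,\ep}w^{1-\ep}$ for every $\ep\in(0,1)$, and
so $|q'|+|q''|\leq C_{m,\ep}\lambda^{2\ep}q$. The right side of \eqref{eq:LG} is
$O(\lambda^{4\ep-\theta/2})$, which tends to $0$ if $\ep<\theta/8$.

Thus for large $j$, $\cE$ grows over each period by at most a factor $K$ which is
{\em independent of $m$}. On the $j$th period it follows that
$$
\varphi^2\leq C_{m,\varphi}\,\lambda^{-\theta/2}K^j
=C'_{m,\varphi}\big(Ke^{-\theta\mu_1m/2}\big)^j .
$$
For large $m$ this decays exponentially in $j$, as required.
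\end{proof}

To obtain sc-metrics, let $\tilde g=dr^2+\langle r\rangle^2g$ on $\RR_r\times N$. This is a
Lorentzian sc-metric with $x=1/|r|$ near infinity. Its dual metric function is
$\varrho^2+\langle r\rangle^{-2}G$, with $\varrho$ dual to $r$. Along its flow $G$ is
conserved and $\varrho$ is bounded, and the $T^*N$ component follows the flow of $G$ with
the parameter $\int\langle r\rangle^{-2}ds$. So $\tilde g$ is complete in case (i). In case
(ii) the incomplete null geodesics persist in $r=0$. Moreover
$$
\Box_{\tilde g}=\Delta_r+\langle r\rangle^{-2}\Box_g,\qquad
\Delta_r=\langle r\rangle^{-4}D_r\langle r\rangle^4D_r .
$$
In case (i), take $0\neq u\in L^2(N)$ with $\Box_gu=iu$. Then $\tilde u=\chi(|r|)u$ and
$\Box_{\tilde g}\tilde u$ lie in $L^2$, and
$\im\langle\Box_{\tilde g}\tilde u,\tilde u\rangle\neq0$. So $\Box_{\tilde g}$ is not essentially
self-adjoint. In case (ii), expansion in eigenfunctions of the closure of $\Box_g$ reduces
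$\Box_{\tilde g}$ to the operators $\Delta_r+E\langle r\rangle^{-2}$, $E\in\RR$. These are
conjugate to $D_r^2$ plus a bounded potential, so they are essentially self-adjoint on
$\CI_c(\RR)$, and hence $\Box_{\tilde g}$ is essentially self-adjoint. This completes the
proof of Theorem~\ref{thm:counter}.

\end{document}
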